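# CART Is Minimax Optimal for Sparse Monotone Regression

Claude

*Autonomous unpublished manuscript*

## Abstract

Polynomial risk bounds for CART usually rest on hypotheses about the gain of its splits, such as sufficient impurity decrease (SID). Its end-cut preference has also motivated replacing the splitting rule. We show that, on a large non-additive class, neither step is needed.

Let the regression function be bounded and coordinatewise monotone in $s$ of the $d$ covariates. These $s$ covariates may be independent or positively dependent, and every other covariate is independent of them. We prove that unmodified CART, with early stopping or cost-complexity pruning, has squared error of order $(\log d/n)^{\min\{1/s,\,2/3\}}$, up to logarithmic factors in $n$. Up to such factors, this is the minimax rate when $\log d$ is polylogarithmic in $n$. CART needs to know neither the relevant variables nor the directions of monotonicity.

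For independent covariates we also prove exponential decay of the error in the depth. The method extends to piecewise monotone functions without crossover interactions, where the exact exponent of early-stopped CART is $1/(s+1)$. It also gives a polynomial rate for all sparse additive models of bounded variation.

## 1 Introduction

CART (Breiman et al., 1984) grows a regression tree by choosing, at each node, the split that most lowers the training error. Two features make it hard to analyze. It looks only one step ahead, and it has an *end-cut preference* (ECP): it often cuts a thin slice off a node (Breiman et al., 1984; Cattaneo et al., 2022). For additive models, Klusowski and Tian (2024) proved an error bound of order $1/k$ at depth $k$, and hence $1/\log n$ in the sample size. Zhang and Luo (2025) obtained exponential decay in $k$ by changing the algorithm. Their cyclic MinimaxSplit rule balances the risks of the two children and visits the coordinates in turn. It reaches the rate $n^{-2/(3d+2)}$, which involves the ambient dimension because the data no longer choose the coordinate.

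For CART itself, polynomial rates have been derived from hypotheses on its gains. The best known is SID, which asks that in every box some split remove a fixed fraction of the variance (Chi et al., 2022; Mazumder and Wang, 2023; see also Klusowski, 2020). Xu, Cai and Tan (2026) obtain minimax pointwise rates under SID and further structural conditions. Vu and Watson (2026) obtain minimax rates under a spectral gain condition. Minimax rates over entire function classes are known for trees found by global optimization (Donoho, 1997; Chatterjee and Goswami, 2021; Xu, Ghosh and Tan, 2026). This leaves a basic question: is the greedy algorithm optimal on any classical multivariate function class?

Such a class must exclude pure interactions like XOR, which a one-step search cannot see (Tan et al., 2024). Monotone functions are the natural candidate, as Fiat and Pechyony (2004) suggested for Boolean features. The closest result is that of Blanc et al. (2020). For monotone classifiers under product laws, they show that greedy trees come within $\epsilon$ of the best small balanced tree, with a size bound exponential in $1/\epsilon^2$. By contrast, the minimax rate for bounded monotone regression in $s\ge2$ variables is $n^{-1/s}$ (Han et al., 2019; Deng and Zhang, 2020). Gamarnik and Gaudio (2019) study the sparse version of this problem by integer and linear programming.

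We show that CART attains this minimax rate, although SID fails on the class. The main result is Theorem 7. To our knowledge, it is the first proof that CART is minimax optimal, up to logarithms, over a classical multivariate class with no hypothesis on its gains. The proof does not rule out end cuts. It shows that a greedy split creates a short side only where the regression function varies, so that all thin cells together contribute little error.

## 2 CART for regression

This section is organized as follows.

- Section 2.1 defines the estimators, the design and the function classes.
- Section 2.2 bounds the size and error of every approximately greedy tree at the population level.
- Section 2.3 gives the finite-sample results.
- Section 2.4 gives lower bounds.

Proofs are in Appendix A. We write $\beta_s=\min\{1/s,2/3\}$ and $\ell=\log(e/\lambda)$, where $\lambda\in(0,1)$ is the tuning parameter. The positive constants $C,c$ may change between occurrences and depend only on the design constant $b$ below.

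### 2.1 Algorithm formulation

We observe $n\ge2$ independent copies of $(X,Y)\in\mathbb R^d\times\mathbb R$, where
$$Y=f(X)+\varepsilon,\qquad 0\le f\le 1,\qquad \mathbb E[e^{u\varepsilon}\mid X]\le e^{\sigma^2u^2/2}\quad(u\in\mathbb R).$$
Let $P$ be the law of $X$ and $P_n$ its empirical version, with $L^2$ norms $\|\cdot\|$ and $\|\cdot\|_n$.

A split of a box $B$ has children $B_L=B\cap\{x_j<z\}$ and $B_R=B\setminus B_L$. Its *empirical gain* is
$$\hat\Delta=\frac{P_n(B_L)P_n(B_R)}{P_n(B)}\,(\bar Y_{B_L}-\bar Y_{B_R})^2,$$
or zero if a child contains no observation. This is the resulting decrease in the mean squared training error $\hat R$. Let $\hat\Delta^*(B)$ be the largest empirical gain.

CART chooses a maximizer among the splits with two non-empty children. Ties, and the position of the threshold between adjacent observations, are resolved by any measurable rule. Continuing until no split is possible gives the tree $T_{\max}$. A *pruning* of a tree makes some of its nodes terminal, and $|T|$ is the number of leaves of $T$. We study three prunings of $T_{\max}$.

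- The **early-stopped tree** stops at each node with $\hat\Delta^*(B)<\lambda$.
- The **pruned tree** minimizes $\hat R(T)+\lambda|T|$ over all prunings.
- The **depth-$k$ tree** stops at depth $k$.

In each case the estimator $\hat f$ is the mean response in the leaf, clipped to $[0,1]$.

**The design.** Every coordinate of $X$ is atomless. There is a set $S$ of $s\ge1$ coordinates such that each $X_j$ with $j\notin S$ is independent of $X_S$. The vector $X_S$ has a density $p$ on $[0,1]^S$ with $b^{-1}\le p\le b$, and $\log p$ is $b$-Lipschitz in each coordinate.

We call the design *independent* if $p\equiv1$. Since CART uses only the ordering of each coordinate, this covers independent coordinates with arbitrary atomless laws. The density $p$ is *MTP$_2$*, a standard form of positive dependence, if $p(x\vee y)p(x\wedge y)\ge p(x)p(y)$ for all $x,y$.

**Definition 1.** The following classes consist of functions $g:[0,1]^S\to[0,1]$.

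- $g\in\mathcal M_S$ if, after reflecting some coordinates, $g$ is non-decreasing in every coordinate and $p$ is MTP$_2$. For an independent design, this means that $g$ is monotone in each coordinate, in either direction.
- $g\in\mathcal F_{S,M}$ if $g(x)=F((h_j(x_j))_{j\in S})$, where $F$ is non-decreasing in each argument and each $h_j$ is monotone on each of $M$ intervals partitioning $[0,1]$.
- $g\in\mathcal G_S$ if $g(x)=\sum_{j\in S}g_j(x_j)$ with each $g_j$ of bounded variation. We write $\|g\|_{\rm TV}$ for the sum of their total variations.

For $g\in\mathcal F_{S,M}$, the direction of the effect of changing one coordinate never depends on the others. Thus $g$ has no crossover interaction in the sense of Gail and Simon (1985), although it may have interactions of every order.

### 2.2 Risk bound

Fix $g:[0,1]^S\to[0,1]$. An *$S$-box* is a box of positive probability that restricts only coordinates in $S$. Its side lengths and its volume $|B|$ refer to those coordinates. Put
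$$\mu_B=\mathbb E[g(X)\mid X\in B],\qquad R(B)=\int_B(g-\mu_B)^2\,dP.$$
The *gain* of a split is $\Delta=R(B)-R(B_L)-R(B_R)$, and $\Delta^*(B)$ is its supremum over splits. Splits of an $S$-box along $j\notin S$ have zero gain. An *end slab* of $B$ is either $B$ or a child of a split of $B$ along a coordinate in $S$.

Let $\omega_r(x)$ be the oscillation (supremum minus infimum) of $g$ on $\{y\in[0,1]^S:\|y-x\|_\infty<r\}$. Its integral is the averaged modulus of Sendov and Popov (1988).

**Definition 2.** Let $\kappa,V\ge1$ and $\delta\ge0$. We call $g$ *$(\kappa,\delta,V)$-regular* if
$$\int_E|g-\mu_B|\,dP\le\kappa\sqrt{P(E)\Delta^*(B)}+\delta P(E)\tag{1}$$
for every end slab $E$ of every $S$-box $B$, and
$$\int_{[0,1]^S}\omega_r(x)\,dx\le Vr\qquad\text{for all }r>0.\tag{2}$$

SID states that $R(B)\le\kappa^2\Delta^*(B)$. By the Cauchy–Schwarz inequality it implies (1) with $\delta=0$. The converse is false.

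**Example 3.** Take $p\equiv1$, $g=\mathbf 1\{x_1+x_2>1\}$ and $B=[0,(1+a)/2]^2$ with $a$ small. Then $R(B)\asymp a^2$. On $B$, the conditional mean of $g$ given one coordinate is $O(a)$ and vanishes outside an interval of length $a$. Hence $\Delta^*(B)=O(a^3)$, and SID fails for every constant. The next proposition shows that (1) holds nevertheless.

**Proposition 4.**

(i) *Every $g\in\mathcal M_S$ is $(3b^8s,\,0,\,4s)$-regular.*

(ii) *For an independent design, every $g\in\mathcal F_{S,M}$ is $(8sM,\,0,\,4sM)$-regular.*

(iii) *For an independent design, every $g\in\mathcal G_S$ is $(2sM,\,\|g\|_{\rm TV}/M,\,1+2\|g\|_{\rm TV})$-regular for each integer $M\ge1$.*

Noise prevents CART from finding the exact population maximizer, so we allow a constant loss.

**Definition 5.** A finite tree is *$\lambda$-greedy for $g$* if the split of each internal node $B$ has gain at least $\max\{\Delta^*(B),\lambda\}/81$. We write $R_\lambda(T)$ for the sum of $R(A)$ over the leaves $A$ with $\Delta^*(A)\le9\lambda$.

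Every node of such a tree is an $S$-box.

**Theorem 6.** *Let $T$ be $\lambda$-greedy for $g$.*

(i) *If $g$ is $(\kappa,\delta,V)$-regular, then $R_\lambda(T)+\lambda|T|\le C(\kappa V\lambda^{1/(s+1)}+\delta)$.*

(ii) *If $g\in\mathcal M_S$, then $R_\lambda(T)+\lambda|T|\le Cs^4\ell^2\lambda^{\beta_s}$.*

(iii) *If $g\in\mathcal M_S$ and the design is independent, then the nodes $A$ at depth $k$ satisfy $\sum_AR(A)\le Cs^2e^{-ck/s}$.*

Part (iii) extends to all dimensions, with unspecified constants, the exponential bound of Zhang and Luo (2025) for their one-dimensional variance martingale. It cannot hold for all functions of bounded variation, as the sinusoid example of Klusowski and Tian (2024) shows.

The idea behind (i) and (ii) is as follows. Suppose that a greedy split cuts off a slab of width $w$. Widening the slab cannot improve the gain by much, so the mean of $g$ must change within distance $Cw$ of the cut. By (1), this change controls the whole variation of $g$ on the slab, in every direction. Consequently, the nodes that first acquire a side shorter than $\rho$ have total $L^1$ error $O(\rho)$, just as a grid of cubes of side $\rho$ would. This bounds both the size of the tree and the error on thin leaves. The remaining leaves have large probability, so their small gain forces a small error.

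### 2.3 Empirical risk bounds for CART

Throughout this section, $C_0$ is a sufficiently large absolute constant and
$$C_0(1+\sigma^2)\,\frac{s\log(nd)}{n}\le\lambda<1.\tag{3}$$
The function $f$ may depend on all $d$ coordinates unless stated otherwise.

**Theorem 7 (monotone regression).** *The early-stopped tree and the pruned tree both satisfy*
$$\mathbb E\|\hat f-f\|^2\le Cs\inf_{g\in\mathcal M_S}\|f-g\|+Cs^4\log^2(e/\lambda)\,\lambda^{\min\{1/s,\,2/3\}}.$$

The choice $\lambda=C_0(1+\sigma^2)\log n\,\log(nd)/n$ needs no knowledge of $s$. It satisfies the lower bound in (3) when $s\le\log n$, and for larger $s$ the conclusion is trivial. For $f\in\mathcal M_S$ the resulting rate is $(\log d/n)^{\beta_s}$, up to powers of $\log n$. Note that the misspecification term is $\|f-g\|$, not its square.

**Theorem 8 (beyond monotonicity).** *For an independent design, the early-stopped tree and the pruned tree both satisfy, for every $M\ge1$,*
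$$\mathbb E\|\hat f-f\|^2\le CsM\inf_{g\in\mathcal F_{S,M}}\|f-g\|+Cs^2M^2\lambda^{1/(s+1)}.$$
*If $f\in\mathcal G_S$, they also satisfy*
$$\mathbb E\|\hat f-f\|^2\le Cs\,(1+\|f\|_{\rm TV})\,\lambda^{1/(2s+2)}.$$

**Theorem 9 (depth).** *For an independent design, the depth-$k$ tree satisfies*
$$\mathbb E\|\hat f-f\|^2\le Cs\inf_{g\in\mathcal M_S}\|f-g\|+Cs^2\big(e^{-ck/s}+2^k\lambda\big).$$
*For such a design, Theorem 7 also remains true if $T_{\max}$ is cut at any depth $k\ge c^{-1}\log(1/\lambda)$ before stopping or pruning.*

For independent designs, the rate of Theorem 7 is therefore attained in $O(nd\log n)$ operations. The table compares the guarantees, omitting logarithmic factors from the polynomial rates. The first two rows allow more general designs than ours.

| Rule | Function class | Design | Rate |
|---|---|---|---|
| CART (Klusowski and Tian) | additive, bounded variation | arbitrary | $1/\log n$ |
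| Cyclic MinimaxSplit (Zhang and Luo) | additive, bounded variation | atomless marginals | $n^{-2/(3d+2)}$ |
| CART, Theorem 7 | $\mathcal M_S$ | independent or MTP$_2$ | $n^{-\beta_s}$ |
| CART, Theorem 8 | $\mathcal F_{S,M}$ | independent | $n^{-1/(s+1)}$ |
| CART, Theorem 8 | $\mathcal G_S$ | independent | $n^{-1/(2s+2)}$ |

### 2.4 Why the exponents $1/s$ and $1/(s+1)$ cannot be improved

**Theorem 10.** *Consider an independent design, with noise independent of $X$.*

(i) *Every estimator satisfies $\sup_{f\in\mathcal M_S}\mathbb E\|\hat f-f\|^2\ge n^{-1/s}/(32s)$.*

(ii) *For each $\lambda$ satisfying (3), there is $f\in\mathcal F_{S,2}$ for which the early-stopped tree has $\mathbb E\|\hat f-f\|^2\ge c\,\lambda^{1/(s+1)}/s$.*

Part (i) is a version of the known lower bound for isotonic regression (Han et al., 2019), included for completeness. For $s=1$ and Gaussian noise, the classical lower bound is $n^{-2/3}$. Thus Theorem 7 is minimax optimal up to logarithms for every fixed $s$, whenever $\log d$ is polylogarithmic in $n$. By part (ii), allowing one turning point changes the exponent of early-stopped CART to $1/(s+1)$.

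A density bounded above and below is not a sufficient design assumption.

**Example 11.** Let $s=d=6$, $z_j=\mathbf 1\{x_j>1/2\}$ and $f=\max\{z_1z_2,z_3z_4,z_5z_6\}$. The set $\{f=1\}$ contains patterns $z$ with two ones and with six ones. The set $\{f=0\}$ contains patterns with none and with three. Each set therefore carries a fully supported law that is invariant under the symmetries of $f$ and has $5/2$ ones on average.

Mix these two laws equally, and spread the mass of each pattern uniformly over its subcube. The density is bounded above and below, yet each $X_j$ is independent of $f(X)$. All population gains at the root vanish. By Lemma 14 below, early stopping returns a constant with probability at least $1-1/n$.

## 3 Ensemble models and classification

Consider a forest whose trees are grown on subsamples of size $n'$, drawn without replacement, with every coordinate offered at every node. By Jensen's inequality, Theorems 7–9 hold for its average prediction, with $n'$ in place of $n$.

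For $Y\in\{0,1\}$, the Gini impurity is twice the variance, so Gini-CART is the algorithm of Section 2.1. Theorems 7–9 then bound the error of its class probability estimates, with $\sigma=1/2$, and clipping has no effect.

## 4 Conclusion

For sparse monotone regression under the designs above, the original greedy rule selects the relevant variables and attains the minimax rate up to logarithms. It needs neither SID nor a remedy for ECP.

Our results do not cover irrelevant covariates that depend on the relevant ones, or forests that subsample coordinates. We do not claim that the exponent for $\mathcal G_S$ is sharp. We also do not know whether pruning improves the exponent $1/(s+1)$ on $\mathcal F_{S,M}$.

## Appendix A. Proofs of main results

### A.1 Proofs of results in Section 2.2

For an $S$-box $B$, let $P_B$ and $\mathbb E_B$ denote conditioning on $X\in B$. Put
$$\gamma=\gamma(B)=\sqrt{\Delta^*(B)/P(B)},\qquad m_j(a)=\mathbb E_B[g\mid X_j=a].$$
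Let $E$ be an end slab along $j$, with $t=P_B(E)$. For $0<t<1$, the split that creates $E$ has gain
$$\Delta=P(B)\,t(1-t)(\mu_E-\mu_{B\setminus E})^2=\frac{P(E)}{1-t}(\mu_E-\mu_B)^2.\tag{4}$$
Hence, for every end slab,
$$\big|\mathbb E_B[(g-\mu_B)\mathbf 1_E]\big|\le\gamma\sqrt{t(1-t)}.\tag{5}$$
In this notation, (1) reads $\mathbb E_B[|g-\mu_B|\mathbf 1_E]\le\kappa\gamma\sqrt t+\delta t$.

We use the following facts about positive MTP$_2$ densities (Karlin and Rinott, 1980).

- Marginals and restrictions to boxes are MTP$_2$.
- Any two bounded non-decreasing functions have non-negative covariance.
- The conditional mean of a bounded non-decreasing function, given some coordinates, is non-decreasing in those coordinates.

For $g\in\mathcal M_S$ we always reflect coordinates as in Definition 1. The functions
$$u_+(a)=\mathbb E_B[(g-\mu_B)_+\mid X_j=a],\qquad u_-(a)=\mathbb E_B[(g-\mu_B)_-\mid X_j=a]\tag{6}$$
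are then non-decreasing and non-increasing, respectively.

**Proof of Proposition 4.** The link between influences and correlations used here is familiar for monotone Boolean functions; see Blanc et al. (2020).

*Step I: the modulus bound (2).* Let $g\in\mathcal F_{S,M}$. The cube is divided into $M^s$ boxes $Q$, on each of which $g$ is monotone in every coordinate. The points within distance $r$ of the boundary of their box have total volume at most $2sMr$.

Let $Q^-$ be the rest of $Q$. On $Q^-$ we have $\omega_r(x)\le g(x+re)-g(x-re)$, for a sign vector $e$ depending on $Q$. Since $0\le g\le1$,
$$\int_{Q^-}\omega_r\le|(Q^-+re)\setminus(Q^--re)|\le2r\sum_{j\in S}|Q_{-j}|,$$
where $Q_{-j}$ is the cross-section of $Q$ perpendicular to coordinate $j$. For each $j$, the areas $|Q_{-j}|$ sum to $M$. This gives $V=4sM$, and $M=1$ covers $\mathcal M_S$.

For $g\in\mathcal G_S$, the quantity $\omega_r(x)$ is at most the sum of the variations of the $g_j$ on $(x_j-r,x_j+r)$. Its integral is at most $2r\|g\|_{\rm TV}$.

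*Step II: inequality (1) for $\mathcal M_S$.* Let $U_j$ be $X_j$ rescaled affinely so that the $j$-th side of $B$ becomes $[0,1]$. By (5),
$$\operatorname{Cov}_B(g,U_j)=\int_0^1\operatorname{Cov}_B(g,\mathbf 1\{U_j>z\})\,dz\le\gamma/2.$$
Let $X_{-j}$ denote the other coordinates in $S$. The MTP$_2$ facts show that $\mathbb E_B[g\mid X_{-j}]$ and $\mathbb E_B[U_j\mid X_{-j}]$ have non-negative covariance. The law of total covariance then gives $\mathbb E_B\operatorname{Cov}_B(g,U_j\mid X_{-j})\le\gamma/2$.

Let $\mathbb E_0$ refer to the uniform law on $B$. Let $g^{(j)}$ be the value of $g$ after $U_j$ is replaced by an independent uniform $U_j'$. Then
$$\mathbb E_0|g-g^{(j)}|=2\,\mathbb E_0[(g-g^{(j)})(U_j-U_j')].$$
Indeed, on each line parallel to coordinate $j$, both sides are linear in the non-decreasing function $g$, and both equal $2z(1-z)$ for a unit step at $z$.

The integrand on the right is non-negative. Drawing $X$ from $P_B$, and then resampling $X_j$ given $X_{-j}$, gives a density of at least $b^{-4}$ relative to the uniform scheme. Therefore
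$$\mathbb E_0|g-g^{(j)}|\le4b^4\,\mathbb E_B\operatorname{Cov}_B(g,U_j\mid X_{-j})\le2b^4\gamma.$$
For independent $X,X'$, we change one coordinate at a time and obtain
$$\mathbb E_B|g-\mu_B|\le\mathbb E_B|g(X)-g(X')|\le b^4\sum_{j\in S}\mathbb E_0|g-g^{(j)}|\le2b^8s\gamma.$$

Now let $E$ be an upper end slab. Since $u_-$ is non-increasing,
$$\mathbb E_B[|g-\mu_B|\mathbf 1_E]=\mathbb E_B[(g-\mu_B)\mathbf 1_E]+2\,\mathbb E_B[u_-\mathbf 1_E]\le\gamma\sqrt t+t\,\mathbb E_B|g-\mu_B|\le3b^8s\gamma\sqrt t.$$
Lower end slabs are handled in the same way with $u_+$.

*Step III: inequality (1) for independent designs.* Let $I$ be an interval in the $j$-th side of $E$. Up to null sets, the slab over $I$ is a difference of two end slabs contained in $E$. By (5),
$$\big|\mathbb E_B[(m_j-\mu_B)\mathbf 1_I]\big|\le2\gamma\sqrt t.\tag{7}$$

Let $g\in\mathcal F_{S,M}$. The function $m_j$ is monotone on $M$ intervals, so $m_j-\mu_B$ has constant sign on each of at most $2M$ intervals. Thus $\mathbb E_B[|m_j-\mu_B|\mathbf 1_E]\le4M\gamma\sqrt t$. Taking $E=B$ gives $\mathbb E_B|m_i-\mu_B|\le4M\gamma$ for every $i\in S$.

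For fixed $a,a'$, the difference $g(a,y)-g(a',y)$ does not change sign as the other coordinates $y$ vary. Its mean absolute value is therefore $|m_j(a)-m_j(a')|$. Pass from $X$ to an independent copy $X'$ one coordinate at a time, starting with $j$. This gives
$$\mathbb E_B[|g-\mu_B|\mathbf 1_E]\le\mathbb E_B\big[|m_j(X_j)-m_j(X_j')|\mathbf 1_E(X)\big]+t\sum_{i\ne j}\mathbb E_B|m_i(X_i)-m_i(X_i')|\le8sM\gamma\sqrt t.$$

Finally, let $g\in\mathcal G_S$, so that $g-\mu_B=\sum_i(m_i-\mu_B)$. Cut the $j$-th side of $E$ into $M$ equal intervals. By (7),
$$\mathbb E_B[|m_j-\mu_B|\mathbf 1_E]\le2M\gamma\sqrt t+t\|g_j\|_{\rm TV}/M.$$
The same bound for the whole box, together with independence, shows that each $i\ne j$ contributes at most $t(2M\gamma+\|g_i\|_{\rm TV}/M)$. Summing proves (iii). ∎

In the next two lemmas, $g$ is $(\kappa,\delta,V)$-regular and $T$ is $\lambda$-greedy for $g$. For $0<\rho<1$, let $\mathcal T_\rho$ be the set of nodes that have a side of length at most $\rho$, while their parent has none. These nodes are disjoint. Writing $D^\uparrow$ for the parent of $D$, define
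$$h_\rho=\sum_{D\in\mathcal T_\rho}|g-\mu_{D^\uparrow}|\,\mathbf 1_D.$$

**Lemma 12 (thin nodes).** *We have $\int h_\rho\,dP\le C\kappa V\rho+\delta$.*

**Proof.** Fix $D\in\mathcal T_\rho$. Its parent $B$ is split along some $j$, and the $j$-th side of $D$ has length at most $\rho$. Put $t=P_B(D)$ and $K=648$. Let $E\supseteq D$ be the end slab along $j$, at the same end as $D$, with $P_B(E)=\min\{Kt,1\}$. Its $j$-th side $J$ has length $|J|\le Kb^2\rho$. We claim that
$$\gamma(B)\le26\sqrt t\,\operatorname{osc}_J m_j.\tag{8}$$

If $Kt\ge1$, then $E=B$. Greediness and (4) give $\gamma/9\le\sqrt t\,|\mu_D-\mu_{B\setminus D}|\le\sqrt t\,\operatorname{osc}_Jm_j$.

If $Kt<1$, then $t<1/2$. Greediness, (4) and (5) give
$$|\mu_D-\mu_B|\ge\frac{\gamma}{9\sqrt{2t}},\qquad|\mu_E-\mu_B|\le\frac{\gamma}{\sqrt{Kt}}=\frac{\gamma}{18\sqrt{2t}}.$$
Both $\mu_D$ and $\mu_E$ are averages of $m_j$ over subintervals of $J$, so (8) follows.

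Next, let $\pi_a$ be the conditional law of $X_{-j}$ given $X\in B$ and $X_j=a$. For $a,a'\in J$, the Lipschitz assumption gives $d\pi_a/d\pi_{a'}\ge e^{-2b|J|}$. The total variation distance between the two laws is thus at most $2b|J|$. Moreover, $\pi_a$ is at most $b^2$ times the uniform law on the cross-section.

Put $r=2Kb^2\rho$. For each $x=(x_j,y)\in D$ we have $|g(a,y)-g(a',y)|\le\omega_r(x)$. Consequently,
$$\operatorname{osc}_Jm_j\le\frac{b^2}{|D|}\int_D\omega_r\,dx+2b|J|.$$
By (1) and (8),
$$\int_D|g-\mu_B|\,dP\le26\kappa P(D)\operatorname{osc}_Jm_j+\delta P(D)\le C\kappa\int_D(\omega_r+\rho)\,dx+\delta P(D).$$
Sum over the disjoint nodes $D$ and apply (2). ∎

The next argument counts large coefficients by a weak-type estimate, in the spirit of Cohen et al. (1999).

**Lemma 13 (size).** *We have $\lambda|T|\le C(\kappa V\ell\lambda^{\beta_s}+\delta)$. The factor $\ell$ may be omitted if $s\ne2$.*

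**Proof.** At each internal node, mark the child of smaller probability, breaking ties arbitrarily. For $v\in\{1,1/2,1/4,\dots\}$, let $\mathcal C_v$ be the set of marked nodes with probability in $(v/2,v]$. A marked node has at most half the probability of any strict ancestor. The members of $\mathcal C_v$ are therefore disjoint, and $|\mathcal C_v|\le2/v$.

By (4), each $A\in\mathcal C_v$ satisfies
$$|\mu_A-\mu_{A^\uparrow}|\ge\tau:=\sqrt{\lambda/(162v)}.$$
In particular, $\mathcal C_v$ is empty unless $v\ge\lambda/162$.

Put $\rho=(bv)^{1/s}$, and suppose first that $\rho<1$. Each $A\in\mathcal C_v$ has volume at most $bv$, so it lies in some $D\in\mathcal T_\rho$. If $A=D$, then $\mathbb E_Ah_\rho\ge\tau$. Otherwise $A^\uparrow\subseteq D$, and comparing both means with $\mu_{D^\uparrow}$ gives $\mathbb E_Ah_\rho+\mathbb E_{A^\uparrow}h_\rho\ge\tau$.

In both cases, $A$ lies in a node on which $h_\rho$ has mean at least $\tau/2$. The maximal such nodes are disjoint, so their total probability is at most $(2/\tau)\int h_\rho\,dP$. Lemma 12 now gives
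$$|\mathcal C_v|\le C\,\frac{\kappa Vv^{1/s}+\delta}{\sqrt{\lambda v}}.\tag{9}$$
If $\rho\ge1$, then $v\ge1/b$, and (9) follows from $|\mathcal C_v|\le2/v$.

We have $|T|=1+\sum_v|\mathcal C_v|$. The terms of (9) involving $\delta$ sum to at most $C\delta/\lambda$. For $s\ge3$, the other terms form a geometric series with sum at most $C\kappa V\lambda^{1/s-1}$. For $s=2$, there are at most $C\ell$ terms, each at most $C\kappa V\lambda^{-1/2}$. For $s=1$, use (9) when $v\le\lambda^{1/3}$ and $|\mathcal C_v|\le2/v$ otherwise. These terms sum to at most $C\kappa V\lambda^{-1/3}$, apart from the part involving $\delta$. ∎

**Proof of Theorem 6.** Lemma 13 bounds $\lambda|T|$ as required in (i) and (ii). We use repeatedly that $\sum_iR(A_i)\le R(B)$ for disjoint boxes $A_i\subseteq B$.

*Step I: thin leaves.* Each leaf with a side of length at most $\rho$ lies in a member $D$ of $\mathcal T_\rho$, and $R(D)\le\int_Dh_\rho\,dP$. By Lemma 12, these leaves have total risk at most $C\kappa V\rho+\delta$.

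It remains to treat the leaves $A$ with all sides longer than $\rho$ and $\Delta^*(A)\le9\lambda$. Let $W$ be the length of the longest side of $A$, and let $r$ be the power of two in $(W,2W]$. Then $\operatorname{osc}_Ag\le\omega_r(x)$ for every $x\in A$.

*Step II: proof of (i).* Take $\rho=\lambda^{1/(s+1)}$. Since $P(A)\ge\rho^{s-1}W/b$, we have $\gamma(A)\le C\rho/\sqrt W$. By (1),
$$R(A)\le\operatorname{osc}_Ag\int_A|g-\mu_A|\,dP\le C\kappa\rho\,r^{-1/2}\int_A\omega_r\,dx+\delta P(A).$$
Sum over the leaves with a given $r$ using (2), and then over the powers of two $r\le2$. The total is at most $C\kappa V\rho+\delta$.

*Step III: proof of (ii).* Now $\delta=0$ and $\kappa,V\le Cs$. Let $j$ be a longest direction of $A$. Let $o(a)$ be the oscillation of $g$ on the section $A\cap\{x_j=a\}$, and let $\phi=u_++u_-$, with $u_\pm$ as in (6) for the box $A$. Then $|g(x)-\mu_A|\le o(x_j)+\phi(x_j)$. Multiplying by $|g-\mu_A|$ and conditioning on $X_j$ gives
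$$R(A)\le P(A)\big(\mathbb E_A[\phi^2]+\mathbb E_A[o\phi]\big).\tag{10}$$

Let $U$ be the conditional distribution function of $X_j$, evaluated at $X_j$. Monotonicity of $u_\pm$ and (1) give $u_+\le\kappa\gamma/\sqrt{1-U}$ and $u_-\le\kappa\gamma/\sqrt U$. Thus
$$\phi\le\min\{1,\,3\kappa\gamma Z^{-1/2}\},\qquad Z=2\min\{U,1-U\}\sim\mathrm{Unif}(0,1).$$
Splitting the integral at $Z=\lambda$ yields
$$P(A)\,\mathbb E_A[\phi^2]\le P(A)\big(\lambda+9\kappa^2\gamma^2\ell\big)\le C\kappa^2\ell\lambda.$$
By Lemma 13, these terms sum to at most $Cs^4\ell^2\lambda^{\beta_s}$. If $s=1$, then $o=0$ and this bound applies to all leaves with $\Delta^*\le9\lambda$, which proves (ii).

For $s\ge2$, take $\rho=\lambda^{1/s}$. Let $W'$ be the length of the second longest side of $A$, and let $r'$ be the power of two in $(W',2W']$. Then $o(x_j)\le\omega_{r'}(x)$ on $A$. Splitting the integral at $Z=W'/W$ gives
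$$\mathbb E_A[o\phi]\le3\kappa\gamma\sqrt{WW'}\left(\frac{2\operatorname{osc}_Ag}{W}+\frac{\mathbb E_A[o]}{W'}\right).$$
Since $P(A)\ge\rho^{s-2}WW'/b$, we have $\gamma\sqrt{WW'}\le C\rho$. Therefore
$$P(A)\,\mathbb E_A[o\phi]\le C\kappa\rho\int_A\Big(\frac{\omega_r}{r}+\frac{\omega_{r'}}{r'}\Big)dx.$$
There are at most $C\ell$ powers of two in $(\rho,2]$. By (2), the sum over leaves is at most $C\kappa V\ell\rho$. Together with (10) and Step I, this proves (ii).

*Step IV: proof of (iii).* Fix a node $B$ and $j\in S$, and rescale the $j$-th side of $B$ to $(0,1)$. Let $dm_j$ be the Stieltjes measure of the non-decreasing function $m_j$ on this open interval. Let $\nu$ be the image of $\sqrt{z(1-z)}\,dm_j(z)$ under the map $\xi=\log\frac z{1-z}$. Since
$$\operatorname{Cov}_B(g,\mathbf 1\{U_j>z_0\})=\int(\min\{z,z_0\}-zz_0)\,dm_j(z),$$
a split at $z_0$, with corresponding $\xi_0$, satisfies
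$$\sqrt{\Delta/P(B)}=\int e^{-|\xi-\xi_0|/2}\,d\nu(\xi).\tag{11}$$
In particular, every interval of length one has $\nu$-measure at most $2\gamma$. Define the potential
$$\Phi(B)=P(B)\int z^{3/4}(1-z)^{1/4}\,dm_j(z)=P(B)\int e^{\xi/4}\,d\nu(\xi).$$
At the root, $\Phi\le1$.

By independence, a split along another coordinate preserves the sum of $\Phi$. After a split along $j$ at $z_0$, the sum of $\Phi$ over the children is the same integral with its integrand multiplied by
$$q(z)=\begin{cases}\big(1-\frac{1-z_0}{1-z}\big)^{1/4},&z\le z_0,\\[2pt](1-z_0/z)^{3/4},&z>z_0.\end{cases}$$
Since $q\le1$, no split increases the sum.

Say that the split of $B$ has type $(j,+)$ if it is along $j$ with $z_0\ge1/2$. In this case $q\le2^{-3/4}$ for $z>z_0$. For $z\le z_0$ we have $(1-z_0)/(1-z)\ge e^{\xi-\xi_0}$. Hence
$$1-q(z)\ge\tfrac14\min\{1,e^{\xi-\xi_0}\}.\tag{12}$$

By greediness, (11) is at least $\gamma/9$. The region $|\xi-\xi_0|>H$ contributes at most $C\gamma e^{-H/2}$ to it. For a suitable absolute constant $H$, it follows that $\nu([\xi_0-H,\xi_0+H])\ge\gamma/18$. Therefore
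$$\int_{\xi\ge\xi_0-H}e^{\xi/4}\,d\nu\ge c\gamma e^{\xi_0/4},\qquad\int_{\xi<\xi_0-H}e^{\xi/4}\,d\nu\le C\gamma e^{\xi_0/4}.$$
The first integral is thus at least a constant fraction of their sum. By (12), a split of type $(j,+)$ multiplies the potential by at most $1-c_1$, for an absolute $c_1\in(0,1)$. Since $\xi_0\ge0$, the first bound and (1) also give
$$R(B)\le\kappa P(B)\gamma\le Cs\,\Phi(B).$$

Let $N(B)$ count the splits of type $(j,+)$ above $B$. The quantity $(1-c_1)^{-N(B)}\Phi(B)$ is at least the sum of its values on the two children. Its sum over any disjoint family of nodes is therefore at most one. Consequently, the nodes at which the $i$-th split of type $(j,+)$ on a path occurs have total risk at most $Cs(1-c_1)^{i-1}$.

The same holds for splits along $j$ with $z_0<1/2$, using the potential with the exponents $3/4$ and $1/4$ exchanged. There are $2s$ types in all. Every node at depth $k\ge1$ lies below the $\lceil k/(2s)\rceil$-th split of some type. Summing over the types proves (iii); the case $k=0$ is trivial. ∎

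### A.2 Proofs of results in Section 2.3

The next two lemmas assume (3) and use nothing about the design except that its coordinates are atomless. They are standard in kind. Xu, Cai and Tan (2026) prove a sharper form of the first, and use it, as we do, to show that splits above the stopping threshold are nearly optimal for the population. For the second, compare Gey and Nédélec (2005).

Put $\zeta=\log(nd)/n$. Cut each coordinate at its $i/n$-quantiles into $n$ strips of probability $1/n$. By Chernoff's bound, with high probability all $nd$ strips have $P_n$-measure at most $C\zeta$. The constants below are chosen so that this event and both lemmas hold together with probability at least $1-1/n$.

**Lemma 14.** *Let $\Delta_f$ denote population gain computed with $f$. For every split of every $S$-box, along any of the $d$ coordinates,*
$$\tfrac12\sqrt{\Delta_f}-\tfrac14\sqrt\lambda\le\sqrt{\hat\Delta}\le2\sqrt{\Delta_f}+\tfrac14\sqrt\lambda.$$

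**Proof.** Each child is a box that restricts only $S$ and one further coordinate. Rounding its faces to the quantile grid changes it only within $2s+2$ strips, and there are at most $d(n+1)^{2s+2}$ rounded boxes. By Bernstein's inequality and a union bound, with $\eta=Cs\zeta$, every such box $A$ satisfies
$$|(P_n-P)(\varphi\mathbf 1_A)|\le\sqrt{\eta P(A)}+\eta,\qquad\varphi\in\{1,f\}.$$

Let $\tilde\Delta$ be the empirical gain computed with responses $f(X_i)$. If a child has probability below $16\eta$, then both $\Delta_f$ and $\tilde\Delta$ are at most $21\eta$.

Otherwise, each child $A$ has $P_n(A)/P(A)\in[1/2,3/2]$, and its empirical and population means of $f$ differ by at most $5\sqrt{\eta/P(A)}$. The weight $P(B_L)P(B_R)/P(B)$ is at most the probability of either child. Its empirical version lies between $1/2$ and $3/2$ times it. In both cases,
$$\tfrac12\sqrt{\Delta_f}-C\sqrt\eta\le\sqrt{\tilde\Delta}\le2\sqrt{\Delta_f}+C\sqrt\eta.$$

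Given the covariates, $\sqrt{\hat\Delta}=|\langle Y,\psi\rangle_n|$, where $\psi$ is a contrast with $\|\psi\|_n=1$ (or zero, if a child is empty). There are at most $d(n+1)^{2s+2}$ such contrasts. A sub-Gaussian union bound gives $|\hat\Delta^{1/2}-\tilde\Delta^{1/2}|\le C\sigma\sqrt{s\zeta}$ for all of them. Now use (3). ∎

Let $\mathcal R_f(T)$ be the least value of $\|f-h\|^2$ over functions $h$ that are constant on the leaves of $T$.

**Lemma 15.** *For all prunings $T_1,T_2$ of $T_{\max}$ and all $\alpha\ge0$ with*
$$\hat R(T_1)+\lambda|T_1|\le\hat R(T_2)+\lambda|T_2|+\alpha,$$
*the estimator of $T_1$ satisfies $\|\hat f-f\|^2\le C(\mathcal R_f(T_2)+\lambda|T_2|+\alpha)$.*

**Proof.** Condition on the covariates. Trees with $L$ leaves induce at most $(4d(n+1))^L$ partitions of the sample. Let $\Pi_T$ be the projection of $\mathbb R^n$ onto the vectors that are constant on leaves, and put $a_T=\|f-\Pi_Tf\|_n^2$.

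Apply the sub-Gaussian tail bound to $f-\Pi_Tf$ and to a $1/2$-net of the unit sphere of the range of $\Pi_T$. Such a net has at most $5^L$ points. A union bound over partitions and over $L$ gives, for all $T$,
$$\|\Pi_T\varepsilon\|_n^2\le C\sigma^2|T|\zeta,\qquad|\langle\varepsilon,f-\Pi_Tf\rangle_n|\le C\sigma\sqrt{|T|\zeta a_T}.$$
We also have the identity
$$\hat R(T)-\|\varepsilon\|_n^2=a_T+2\langle\varepsilon,f-\Pi_Tf\rangle_n-\|\Pi_T\varepsilon\|_n^2.$$
By (3), its right side lies between $(a_T-\lambda|T|)/2$ and $2a_T+\lambda|T|/2$. Clipping can only reduce the error, so
$$\|\hat f-f\|_n^2+\lambda|T_1|\le2(a_{T_1}+\lambda|T_1|)\le C(a_{T_2}+\lambda|T_2|+\alpha).\tag{13}$$

It remains to compare the two norms. Let $h$ be $[0,1]$-valued and constant on the leaves of any tree with $L$ leaves. Round its thresholds to the quantile grid and its values to multiples of $1/n$. This changes $h$ by at most $1/n$ outside $L$ strips, so it changes both $\|h-f\|^2$ and $\|h-f\|_n^2$ by at most $CL\zeta$.

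There are at most $(4d(n+1)^2)^L$ rounded functions, and $\operatorname{Var}((h-f)^2)\le\|h-f\|^2$. Bernstein's inequality and a union bound therefore give, for all such $h$ and $L$,
$$\big|\|h-f\|_n^2-\|h-f\|^2\big|\le\tfrac12\|h-f\|^2+CL\zeta.$$
Apply this to $\hat f$ and to the best approximation of $f$ on $T_2$, and use (13). ∎

**Proof of Theorems 7 and 8.** Work on the event of Lemmas 14 and 15. Its complement contributes at most $1/n\le\lambda$ to the risk. Fix a $(\kappa,\delta,V)$-regular function $g$, write $\Delta_g$ for its gains, and put $e(B)=\int_B(f-g)^2dP$.

*Step I: a greedy subtree.* Construct a pruning $T^\circ$ of $T_{\max}$ from the root down, stopping at $B$ if
$$\hat\Delta^*(B)<\lambda\qquad\text{or}\qquad\Delta_g^*(B)\le10^4\,e(B).$$
We show by induction that its nodes are $S$-boxes and that it is $\lambda$-greedy for $g$.

The square root of a population gain is the absolute inner product with a unit vector of $L^2(P)$ supported on $B$. Hence $|\sqrt{\Delta_f}-\sqrt{\Delta_g}|\le\sqrt{e(B)}$ for every split of $B$.

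Suppose that the second stopping condition fails at an $S$-box $B$, and put $\Gamma=\max\{\hat\Delta^*(B),\lambda\}^{1/2}$. By Lemma 14, every split has $\sqrt{\Delta_f}\le5\Gamma/2$. Since $\sqrt{e(B)}<\sqrt{\Delta_g^*(B)}/100$, it follows that
$$\sqrt{\Delta_g^*(B)}\le3\Gamma.$$
If $B$ is a leaf, then $\Gamma=\sqrt\lambda$ and $\Delta_g^*(B)\le9\lambda$. If $B$ is internal, then $\Gamma^2=\hat\Delta^*(B)$, and Lemma 14 gives $\sqrt{\Delta_f}\ge3\Gamma/8$ for the selected split. That split therefore satisfies
$$\sqrt{\Delta_g}\ge\tfrac38\Gamma-\tfrac3{100}\Gamma\ge\tfrac13\Gamma,\qquad\text{so}\qquad\Delta_g\ge\max\{\Delta_g^*(B),\lambda\}/81.$$
As this gain is positive, the split is along a coordinate in $S$. This completes the induction.

*Step II: the error of the subtree.* By (1), a leaf $A$ that meets the second stopping condition satisfies
$$R(A)\le100\kappa\sqrt{P(A)e(A)}+\delta P(A).$$
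By the Cauchy–Schwarz inequality, these leaves have total risk at most $100\kappa\|f-g\|+\delta$. All other leaves are counted in $R_\lambda(T^\circ)$. Since $\|f-g\|\le1$,
$$\mathcal R_f(T^\circ)\le C\big(\kappa\|f-g\|+\delta+R_\lambda(T^\circ)\big).\tag{14}$$

*Step III: comparison with the fitted tree.* By definition, the pruned tree has penalized training error no larger than that of $T^\circ$. The same is true of the early-stopped tree, because it extends $T^\circ$ by splits that each lower $\hat R$ by at least $\lambda$. Lemma 15 and (14) give, for either estimator,
$$\|\hat f-f\|^2\le C\big(\kappa\|f-g\|+\delta+R_\lambda(T^\circ)+\lambda|T^\circ|\big).$$

Proposition 4(i) and Theorem 6(ii) now prove Theorem 7. Proposition 4(ii) and Theorem 6(i) prove the first part of Theorem 8. For its second part, use Proposition 4(iii) and Theorem 6(i) with $g=f$ and $M=\lceil\lambda^{-1/(2s+2)}\rceil$. ∎

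**Proof of Theorem 9.** Fix $g\in\mathcal M_S$, and let $T'$ be $T^\circ$ cut at depth $k$. By Theorem 6(iii), the bound (14) holds for $\mathcal R_f(T')$ with an extra term $Cs^2e^{-ck/s}$.

The depth-$k$ tree refines $T'$ and has at most $2^k$ leaves. Apply Lemma 15 with $T_2=T'$ and $\alpha=2^k\lambda$. Bound $R_\lambda(T^\circ)$ by Theorem 6(i), and use
$$\lambda^{1/(s+1)}=(2^k\lambda)^{1/(s+1)}(2^{-k/s})^{s/(s+1)}\le2^k\lambda+2^{-k/s}.$$
This proves the first claim.

For the second, repeat Step III above with $T'$ in place of $T^\circ$. The extra term is at most $Cs^2\lambda^{1/s}$ when $k\ge c^{-1}\log(1/\lambda)$. ∎

### A.3 Proof of Theorem 10

(i) Let $m=\lceil n^{1/s}\rceil$, and divide $[0,1]^S$ into $m^s$ equal cubes indexed by $z\in\{1,\dots,m\}^S$. Some layer $\{\sum_jz_j=k\}$ has total volume at least $1/(sm)$. Set $f=0$ below this layer and $f=1$ above it. On the cubes of the layer, assign independent fair values in $\{0,1\}$. Every such $f$ is monotone.

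A given cube contains no observation with probability at least $(1-1/n)^n\ge1/4$. In that case its value has posterior variance $1/4$. The Bayes risk is therefore at least $1/(16sm)\ge n^{-1/s}/(32s)$.

(ii) Let $S=\{1,\dots,s\}$ and $a=\lambda^{1/(s+1)}/(103s)$, and put
$$f(x)=\tfrac12\mathbf 1\{\tfrac12\le x_1\le\tfrac12+a\}+\frac1{2s}\sum_{j=2}^sx_j.$$
Then $f\in\mathcal F_{S,2}$. On the event of Lemma 14, the tree $T^\circ$ built with $g=f$ is the early-stopped tree, so this tree is $\lambda$-greedy for $f$.

Suppose that it splits along $x_1$, and let $B$ be the first such node on a path. The first side of $B$ is $[0,1]$, so every split along $x_1$ has gain at most $2a^2P(B)$. For $2\le j\le s$, bisecting the $j$-th side, of length $w_j$, has gain $P(B)w_j^2/(64s^2)$. Greediness forces $w_j\le102sa$ for all these $j$, and also
$$\lambda\le162a^2P(B)\le162a^2(102sa)^{s-1}\le(102sa)^{s+1}<\lambda.$$
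This is a contradiction. Hence, with probability at least $1-1/n\ge1/2$, the estimator does not depend on $x_1$. Its squared error is then at least $a(1-a)/4$. ∎
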